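\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newcommand{\N}{\mathbb N}
\newcommand{\Nb}{\overline{\mathbb N}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\ep}{\varepsilon}
\newcommand{\emp}{\operatorname{emp}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\vol}{\operatorname{vol}}

\title{Thoma's Theorem in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random sequence of $d$-dimensional Young diagrams, growing one cell at a time, is \emph{central} if all ways of reaching a given diagram are equally likely. For $d=2$ the ergodic central measures are described by Thoma's theorem. We prove (Theorem~\ref{thm:planch}) that for every $d$ exactly one central measure gives zero frequency to the coordinate hyperplanes. This is the analogue of the Plancherel measure. More generally, we solve Vershik's classification problem (Theorem~\ref{thm:main}): an ergodic central measure is determined by the frequencies of lines, planes and higher flats, and every admissible family of frequencies occurs. Each of these measures also has a limit shape. The proof builds on a covering argument from Aires's proof of the Kahn--Saks conjecture~\cite{Air}.
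\end{abstract}

\section{Introduction}
Fix $d\ge2$, let $\N=\{1,2,\dots\}$, and order $\N^d$ coordinatewise. A \emph{diagram} is a finite ideal of $\N^d$. A \emph{tableau} of shape $\lambda$ is a linear extension of $\lambda$, viewed as a chain of diagrams $\emptyset=\lambda_0\subset\dots\subset\lambda_n=\lambda$. The law of a random infinite chain $(\lambda_n)$ with $|\lambda_n|=n$ is a \emph{central measure} if, given $\lambda_n$, the first $n$ steps form a uniform tableau, for every $n$. The extreme points of the convex set of central measures are called \emph{ergodic}. Convergence of random tableaux means convergence in law of each fixed number of initial steps. See~\cite{BO} for an account of the case $d=2$.

In that case the ergodic central measures correspond to the extreme characters of the infinite symmetric group, which Thoma~\cite{Tho} classified in 1964. Vershik and Kerov~\cite{VK81} identified his parameters with the frequencies of the rows and columns of $\lambda_n$. When all of these vanish one obtains the Plancherel measure. Other proofs appear in~\cite{Oko,KOO,BG}. They use total positivity, representations or symmetric functions, and these tools have no known counterpart for $d\ge3$.

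Vershik posed the problem of describing the central measures for general $d$; see~\cite{Ver21,Ver22}. In~\cite{Ver22} he stratified them by dimension and classified the one-dimensional stratum, in which almost all cells lie along lines. This is the closest earlier result known to us. In the top stratum, as far as we know, even the existence of an analogue of the Plancherel measure has been open for every $d\ge3$. Approximately central substitutes for $d=3$ are studied numerically in~\cite{DV}. For central measures on general posets, under the name \emph{order-invariant}, see Brightwell and Luczak~\cite{BL}.

We show that this measure exists and is unique.

\begin{theorem}\label{thm:planch}
For every $d\ge2$ there is exactly one central measure under which, almost surely,
\[
|\{x\in\lambda_n:x_i=1\}|=o(n)\qquad(1\le i\le d).
\]
It is ergodic, and it is the limit of the uniform tableau of the cube $[m]^d$ as $m\to\infty$.
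\end{theorem}

Theorem~\ref{thm:planch} is a special case of Theorem~\ref{thm:main}, for which we need some notation. Let $\Nb=\N\cup\{\infty\}$ be the one-point compactification of $\N$. For a nonempty diagram $\lambda$, let $\emp(\lambda)$ be the uniform probability measure on its cells, regarded as a measure on the countable compact space $\Nb^d$. Let $\Omega_d$ be the set of probability measures $\alpha$ on $\Nb^d$ such that
\[
\alpha(\N^d)=0,\qquad \alpha(a)\ge\alpha(a+e_i)\quad\text{whenever }a_i<\infty,
\]
with the topology of weak convergence. For $d=2$ this is the Thoma simplex: $\alpha(\infty,j)$ and $\alpha(j,\infty)$ are the frequencies of the $j$th row and column, and $\alpha(\infty,\infty)$ is the remaining mass.

\begin{theorem}\label{thm:main}
Let $d\ge2$.
\begin{enumerate}
\item[(a)] Under any central measure, $\emp(\lambda_n)$ converges almost surely to a random element of $\Omega_d$, which we call the \emph{frequency}.
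\item[(b)] For each $\alpha\in\Omega_d$, exactly one central measure $M_\alpha$ has frequency $\alpha$ almost surely. The map $\alpha\mapsto M_\alpha$ is a homeomorphism onto the set of ergodic central measures. Every central measure is the mixture of the $M_\alpha$ according to the law of its frequency.
\item[(c)] If $|\nu_j|\to\infty$, then the uniform tableaux of shape $\nu_j$ converge if and only if $\emp(\nu_j)$ converges to some $\alpha$. The limit is then $M_\alpha$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:planch} is the case where $\alpha$ is the point mass at $(\infty,\dots,\infty)$. Indeed, by monotonicity this is the only element of $\Omega_d$ that vanishes on every set $\{a_i=1\}$, and it is the limit of $\emp([m]^d)$.

The uniqueness in Theorem~\ref{thm:main} comes from a limit shape theorem. For $a\in\Nb^d\setminus\N^d$, define the \emph{flat}
\[
\Pi_a=\{x\in\N^d:x_i=a_i\text{ whenever }a_i<\infty\}.
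\]
Its dimension $k(a)$ is the number of infinite coordinates of $a$, and we use those coordinates to identify $\Pi_a$ with $\N^{k(a)}$. In Section~\ref{sec:entropy} we construct, for each $k\ge1$, a function $W_k$ on $(0,\infty)^k$ whose $k$th root is nondecreasing, concave, homogeneous of degree one and comparable to $|x|_1$, with $\vol\{W_k\le1\}=1$. Put
\begin{equation}\label{eq:shape}
\omega_\alpha(t)=\bigcup_a\{x\in\Pi_a:W_{k(a)}(x)\le\alpha(a)t\}.
\end{equation}

\begin{theorem}\label{thm:shape}
If a central measure has frequency $\alpha$ almost surely, then $|\lambda_n\triangle\omega_\alpha(n)|/n\to0$ in probability.
\end{theorem}

For the Plancherel measure with $d=2$, this limit shape was found by Logan and Shepp~\cite{LS} and Vershik and Kerov~\cite{VK77}.

The first obstacle is that frequencies might not be continuous. A large cube has negligible faces, but its first thousand cells could conceivably all lie on those faces. We exclude this with an idea of Aires~\cite[Section 7, Stages 1 and 3]{Air}. The coordinates of a uniform point of an order polytope are a rearrangement of independent uniforms, so their interval counts are known whatever the poset. A small covering number supplies a ball that is too likely to consist of exceptions to these counts. In~\cite{Air} the covering comes from Koml\'os selection, and the counts are transferred to weighted means. Here it comes from counting partitions, and the counts are transferred to the individual layers of a diagram.

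The second obstacle is that we have no formula for the entropy of a tableau with a given slope. We get around this by a comparison argument that needs only concavity and homogeneity.

Section~\ref{sec:layers} treats the layers. Theorem~\ref{thm:main} is deduced from Theorem~\ref{thm:shape} in Section~\ref{sec:reduction}, and Theorem~\ref{thm:shape} is proved in Section~\ref{sec:proof}. Our estimates leave the following open.

\begin{question}
Under the measure of Theorem~\ref{thm:planch}, is $\EE|\{x\in\lambda_n:x_1=1\}|=O(n^{1-1/d})$?
\end{question}

\section{Basic tools}\label{sec:tools}
Throughout, $C$ denotes a large constant and $\eta$ a small positive constant. They may depend on $d$ and on a flat that has been fixed, and may change from line to line.

For a diagram $\mu\subset\N^k$, the \emph{order polytope} $\OO(\mu)$ is the set of nondecreasing functions $\phi:\mu\to[0,1]$. We extend such functions by the value $1$ outside $\mu$, and write
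\[
\Lambda(\phi)=\sum_v\log(1/\phi(v)).
\]
Let $F^\mu$ be uniform in $\OO(\mu)$. It is obtained by placing the order statistics of $|\mu|$ independent uniforms according to an independent uniform tableau~\cite{Sta}. Hence, for $0<p<1$,
\begin{equation}\label{eq:binomial}
|\{F^\mu\le p\}|\sim\operatorname{Bin}(|\mu|,p),\qquad \EE e^{\Lambda(F^\mu)/2}=2^{|\mu|}.
\end{equation}
If $g:\N^k\to(0,1]$ is nondecreasing, then $\phi\mapsto g\phi$ maps $\OO(\mu)$ into $\OO(\mu;g):=\{\phi\in\OO(\mu):\phi\le g\text{ on }\mu\}$. Its Jacobian is $\prod_{v\in\mu}g(v)$, so
\begin{equation}\label{eq:ceiling}
\PP(F^\mu\in\OO(\mu;g))\ge e^{-\Lambda(g)}.
\end{equation}

\begin{lemma}\label{lem:couple}
If $\mu\supseteq\mu'$, then uniform points $X\in\OO(\mu;g)$ and $X'\in\OO(\mu';g)$ can be coupled so that $X\le X'$.
\end{lemma}
\begin{proof}
Given the values of $X$ on $\mu\setminus\mu'$, its restriction to $\mu'$ has the law of $X'$ conditioned on a decreasing event. The set $\OO(\mu';g)$ is closed under pointwise minimum and maximum, so the continuous FKG inequality~\cite{KR} shows that this restriction is stochastically smaller than $X'$. Strassen's theorem gives the coupling.
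\end{proof}

\begin{lemma}\label{lem:stable}
For diagrams $\mu,\mu'$ and $0<p<1$, the laws of the random diagrams $\{F^\mu\le p\}$ and $\{F^{\mu'}\le p\}$ are at total variation distance at most $p\,|\mu\triangle\mu'|$.
\end{lemma}
\begin{proof}
Put $\nu=\mu\cup\mu'$. Lemma~\ref{lem:couple} gives a coupling with $\{F^\nu\le p\}\supseteq\{F^\mu\le p\}$. By \eqref{eq:binomial} the expected difference in size is $p|\nu\setminus\mu|$, which bounds the probability that the two sets differ. Do the same for $\mu'$.
\end{proof}

The next lemma is our covering estimate. It is a form of the known upper bound for higher-dimensional partitions~\cite{BPA}, and the encoding by corners is that of~\cite{AY}. We write $H$ for Shannon entropy.

\begin{lemma}\label{lem:cover}
Let $Y:\N^k\to\{0,1,\dots\}$ be a random nonincreasing array with finite support, and put $|Y|=\sum_vY(v)$. For every $\beta>0$,
\[
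H(Y)\le\beta\,\EE|Y|+C\beta^{-k}.
\]
\end{lemma}
\begin{proof}
Such an array $y$ is determined by the nonnegative array $z(v)=y(v)-\max_iy(v+e_i)$. We have $y(v)\ge\sum_{j\ge0}z(v+je_i)$. Summing over $v$ and averaging over $i$ gives $|y|\ge k^{-1}\sum_v|v|_1z(v)$. Therefore
\[
\log\sum_ye^{-\beta|y|}\le-\sum_{v\in\N^k}\log\bigl(1-e^{-\beta|v|_1/k}\bigr)=\sum_{m\ge1}\frac{(e^{m\beta/k}-1)^{-k}}m\le C\beta^{-k}.
\]
The claim follows from Gibbs' inequality $H(Y)\le\beta\EE|Y|+\log\sum_ye^{-\beta|y|}$.
\end{proof}

We shall work in continuous time. Given a central measure, let $\Gamma_1<\Gamma_2<\cdots$ be an independent Poisson process of rate one. Put $T(x)=\Gamma_n$ if $x$ is added at step $n$, and $T(x)=\infty$ if it is never added. For a uniform tableau of a fixed shape $\nu$, put instead $T=|\nu|F^\nu$ on $\nu$ and $T=\infty$ elsewhere, and consider only times $t\le|\nu|$. In both cases write $\lambda(t)=\{T\le t\}$. Then
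\begin{equation}\label{eq:gibbs}
\text{given }\lambda(t)=\lambda,\text{ the restriction of }T/t\text{ to }\lambda\text{ has the law of }F^\lambda.
\end{equation}
The size $|\lambda(t)|$ is Poisson or binomial with mean $t$, so $\PP(|\lambda(t)|>3t)\le e^{-t}$.

Finally, we record some properties of \eqref{eq:shape}. The piece indexed by $a$ has at most $\alpha(a)t$ cells, since the unit cubes below its cells lie in $\{W_{k(a)}\le\alpha(a)t\}$. For fixed $a$ it has $\alpha(a)t+o(t)$ cells, of which $o(t)$ lie in any fixed proper subflat. Hence two fixed pieces overlap in $o(t)$ cells. The union is an ideal because $\alpha$ is monotone. Thus $\omega_\alpha(t)$ is a diagram, and
\begin{equation}\label{eq:omega}
|\omega_\alpha(t)|=t-o(t),\qquad \emp(\omega_\alpha(t))\to\alpha.
\end{equation}

\section{Decoupling the layers}\label{sec:layers}
The \emph{layers} of a diagram $\lambda\subset\N^k$ are the diagrams $\mu_j=\{v\in\N^{k-1}:(v,j)\in\lambda\}$. Put $F_j(v)=F^\lambda(v,j)$. We show that the first few layers behave almost as if there were no relations between them.

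\begin{proposition}\label{prop:layers}
Let $k\ge2$, $|\lambda|\le n$ and $1\le K\le n^{1/k}$. Let $F^{\mu_1},\dots,F^{\mu_K}$ be independent. For every Borel set $A$,
\[
\PP\bigl((F_1,\dots,F_K)\in A\bigr)\le\exp\Bigl(Cn\bigl(K/n^{1/k}\bigr)^{1/(2k)}\Bigr)\,\PP\bigl((F^{\mu_1},\dots,F^{\mu_K})\in A\bigr)+e^{-n}.
\]
\end{proposition}
\begin{proof}
Put
\[
r=n^{1/k},\qquad \theta=(K/r)^{1/(2k)},\qquad J=\lceil\sqrt{Kr}\,\rceil,\qquad g=F_{J+1}.
\]
Then $J\ge K$, $J/r\le2\theta^k$ and $K/J\le\theta^k$. Since $\Lambda(F_j)$ is nonincreasing in $j$, we have $J\Lambda(g)\le\Lambda(F^\lambda)$. By \eqref{eq:binomial} and Markov's inequality,
\begin{equation}\label{eq:goodg}
\Lambda(g)\le4n/J
\end{equation}
except with probability $2^ne^{-2n}\le e^{-n}$. Condition on all layers above the $J$th, and assume \eqref{eq:goodg}.

Let $X_1,\dots,X_J$ be independent, with $X_j$ uniform in $\OO(\mu_j;g)$. The conditional law of $(F_1,\dots,F_J)$ is that of $(X_1,\dots,X_J)$ given the event $E=\{X_1\le\dots\le X_J\}$. By \eqref{eq:ceiling}, the conditional probability that $(F_1,\dots,F_K)\in A$ is therefore at most
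\[
\PP(E)^{-1}e^{K\Lambda(g)}\,\PP\bigl((F^{\mu_1},\dots,F^{\mu_K})\in A\bigr).
\]
Here $K\Lambda(g)\le4n\theta$, so it remains to prove $\PP(E)\ge e^{-Cn\theta}$.

Discretize each layer by putting $Y_j=\lfloor r\log(1/X_j)\rfloor$. By Jensen's inequality, \eqref{eq:binomial} and \eqref{eq:ceiling},
\[
\EE\Lambda(X_j)\le2\log\EE e^{\Lambda(X_j)/2}\le2|\mu_j|+2\Lambda(g).
\]
Hence $\sum_j\EE|Y_j|\le10rn$. Lemma~\ref{lem:cover}, in dimension $k-1$ and with $\beta=\theta/r$, gives
\[
\sum_jH(Y_j)\le10n\theta+CJ(r/\theta)^{k-1}\le Cn\theta.
\]
Let $q_j(y)=\PP(Y_j=y)$. By Lemma~\ref{lem:couple}, the laws $q_j$ have a coupling in which $Y_1\ge\dots\ge Y_J$. Under any coupling, $\sum_j\log(1/q_j(Y_j))$ has mean $\sum_jH(Y_j)$. So there are arrays $y_1\ge\dots\ge y_J$ with
\[
\prod_jq_j(y_j)\ge e^{-Cn\theta}.
\]

Return to the independent $X_j$. If $Y_j=y_j$ for all $j$, then $X_j\le e^{1/r}X_{j+1}$ for all $j<J$. Multiplying the values of $X_j$ on $\mu_j$ by $e^{-(J-j)/r}$ keeps $X_j$ in $\OO(\mu_j;g)$ and produces a point of $E$. This linear map has Jacobian at least $e^{-Jn/r}\ge e^{-2n\theta}$. Thus $\PP(E)\ge e^{-Cn\theta}$.
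\end{proof}

\begin{corollary}\label{cor:flat}
Fix a flat $\Pi$. For every diagram $\lambda\subset\N^d$ with $|\lambda|\le n$ and every Borel set $A$,
\[
\PP\bigl(F^\lambda|_{\lambda\cap\Pi}\in A\bigr)\le e^{Cn^{1-\eta}}\,\PP\bigl(F^{\lambda\cap\Pi}\in A\bigr)+Ce^{-n/2}.
\]
\end{corollary}
\begin{proof}
We may assume that $n$ is large. Fix the coordinates of $\Pi$ one at a time, each time applying Proposition~\ref{prop:layers} with a constant $K$ and keeping only the $K$th layer. The additive errors are multiplied by factors $e^{O(n^{1-\eta})}$, so their sum is at most $Ce^{-n/2}$.
\end{proof}

We now transfer the counts \eqref{eq:binomial}. For $R\subseteq\N^d$ write $N_R(t)=|\lambda(t)\cap R|$.

\begin{proposition}\label{prop:counts}
Fix a flat $\Pi$ of dimension $k$. Let either $R=\Pi$ and $K=1$, or let $k\ge2$, $K\ge1$ and $R=\{x\in\Pi:x_i\le K\}$ for a free coordinate $i$ of $\Pi$. For $1\le t\le t'$,
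\begin{equation}\label{eq:counts}
\PP\left(\left|\frac{N_R(t)}t-\frac{N_R(t')}{t'}\right|>C\Bigl(\frac K{t^{1/k}}\Bigr)^{\eta}\right)\le Ce^{-\sqrt t}.
\end{equation}
The constants do not depend on $K$, nor on the central measure or shape defining $T$.
\end{proposition}
\begin{proof}
Suppose first that $t'\le2t$. Put $\kappa=K/t^{1/k}\ge1/t$ and $n=3t'$. Condition on $\lambda(t')$, which we may assume has at most $n$ cells. If $\kappa>1$, the claim is trivial with $C=6$.

Otherwise apply \eqref{eq:gibbs} and Corollary~\ref{cor:flat}, followed in the case of a slab by Proposition~\ref{prop:layers} in dimension $k$. For a suitable $\eta\le1/4$, they bound the probability of any event concerning $T/t'$ on $R$ by
\[
e^{C_1t\kappa^{2\eta}}\,\PP_0+Ce^{-n/2}.
\]
Here $\PP_0$ is the probability of that event when the flat, or each layer of the slab, carries an independent uniform point of its own order polytope. In that model $N_R(t)$ is $\operatorname{Bin}(N_R(t'),t/t')$, by \eqref{eq:binomial}. By Hoeffding's inequality it deviates from its mean by more than $C_2t\kappa^\eta$ with probability at most $2\exp(-C_2^2t\kappa^{2\eta}/3)$. Take $C_2^2=3(C_1+1)$ and use $t\kappa^{2\eta}\ge\sqrt t$.

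For general $t'$, pass through the times $t,2t,4t,\dots$. The deviations are bounded by a geometric series, and the failure probabilities sum to at most $Ce^{-\sqrt t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
By \eqref{eq:counts}, $N_\Pi(t)/t$ is Cauchy in probability. Letting $t'\to\infty$ and applying Borel--Cantelli at integer times, we see that it converges almost surely. For a single cell the corresponding limit is zero. The closures of flats and cells are clopen in $\Nb^d$, and by Stone--Weierstrass their indicators span a dense subspace of the continuous functions. As $|\lambda(t)|/t\to1$, it follows that $\emp(\lambda_n)$ converges almost surely.

Any limit $\alpha$ of measures $\emp(\nu_j)$ with $|\nu_j|\to\infty$ lies in $\Omega_d$. Indeed, it vanishes at the isolated points $\N^d$. The clopen sets
\[
U_L(a)=\{x\in\overline{\Pi}_a:x_j>L\text{ whenever }a_j=\infty\}
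\]
decrease to $\{a\}$ as $L\to\infty$, and if $a_i<\infty$, every diagram has at least as many cells in $U_L(a)$ as in $U_L(a+e_i)$. Hence $\alpha(a)\ge\alpha(a+e_i)$.
\end{proof}

The same clopen sets show that $\Omega_d$ is closed, and so compact. Letting $t'\to\infty$ in \eqref{eq:counts}, we also obtain, for a central measure with frequency $\alpha$,
\begin{equation}\label{eq:freq}
\PP\left(\left|\frac{N_R(t)}t-\alpha(\overline R)\right|>C\Bigl(\frac K{t^{1/k}}\Bigr)^{\eta}\right)\le Ce^{-\sqrt t}.
\end{equation}

\section{Reduction to the limit shape}\label{sec:reduction}
\begin{proof}[Proof of Theorem~\ref{thm:main}(b) and (c), assuming Theorem~\ref{thm:shape}]
Suppose that $|\nu_j|\to\infty$ and $\emp(\nu_j)\to\alpha$. There are finitely many diagrams of each size, so the uniform tableaux of shape $\nu_j$ have subsequential limits, and every such limit is central. Along the subsequence, the law of $\lambda(t)$ converges for each fixed $t$. Apply \eqref{eq:counts} with $R=\Pi$ and $t'=|\nu_j|$, and pass to the limit. This gives \eqref{eq:freq} for every flat, with the given $\alpha$ and a larger $C$. So every subsequential limit has frequency $\alpha$ almost surely. By \eqref{eq:omega}, every $\alpha\in\Omega_d$ arises in this way.

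For uniqueness, let $\lambda(\cdot)$ and $\lambda'(\cdot)$ be independent processes coming from two central measures with frequency $\alpha$. Theorem~\ref{thm:shape} gives $|\lambda(t)\triangle\lambda'(t)|/t\to0$ in probability. By \eqref{eq:gibbs} and Lemma~\ref{lem:stable} with $p=1/t$, the total variation distance between the laws of $\lambda(1)$ and $\lambda'(1)$ is at most
\[
\EE\min\{1,\,|\lambda(t)\triangle\lambda'(t)|/t\}\longrightarrow0.
\]
So these laws agree. Conditioning on the size shows that $\lambda_n$ and $\lambda_n'$ have the same law for every $n$, and the two central measures coincide.

Thus $M_\alpha$ is well defined, and $\emp(\nu_j)\to\alpha$ implies convergence to $M_\alpha$. The converse in (c) follows by compactness, since the $M_\alpha$ are distinct. If $\alpha_j\to\alpha$, passing to the limit in \eqref{eq:freq} shows in the same way that $M_{\alpha_j}\to M_\alpha$. A continuous injection of a compact space is a homeomorphism onto its image.

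Finally, centrality means invariance under the countably many involutions that exchange two initial tableaux of the same shape. These preserve the frequency. Conditioning a central measure on its frequency therefore gives central measures, which must be the $M_\alpha$. In particular an ergodic measure has constant frequency. Conversely, if $M_\alpha$ is a proper mixture of two central measures, both have frequency $\alpha$ and so equal $M_\alpha$.
\end{proof}

\section{The entropy of a profile}\label{sec:entropy}
This section follows the usual pattern for variational principles of random surfaces~\cite{CKP,She}; for two-dimensional tableaux see~\cite{Sun}. We give proofs because our profiles may be discontinuous.

Fix $k\ge1$ and let $B=(0,1]^k$. A \emph{grid function} is a function $\phi$ on $\{1/r,2/r,\dots,1\}^k$, which we identify with the step function $\phi(\lceil rx\rceil/r)$ on $B$. For a set $\mathcal A$ of grid functions put
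\[
\Ent_r(\mathcal A)=\log r+r^{-k}\log\vol(\mathcal A).
\]
For $u\in[0,\infty)^k$, let $E_r(u,\ep)$ be the entropy of the set of nondecreasing grid functions that are within $\ep$ of $u\cdot x$ at every grid point. Define
\[
s_\ep(u)=\limsup_{r\to\infty}E_r(u,\ep),\qquad s(u)=\inf_{\ep>0}s_\ep(u),\qquad \sigma(u)=e^{s(u)}.
\]
For a product set, $\Ent_r$ is the average over sites of contributions from the factors. Consider a cube of $m^k$ sites. By scaling, the nondecreasing functions on it that are within $\ep m/r$ of an affine function with gradient $u$ contribute $E_m(u,\ep)$ per site.

We use the following \emph{gluing} operation. Let $f$ be a nondecreasing grid function and $m\le r$. Cut the grid into cubes with $m$ sites per side, truncated at the upper faces and indexed by $j\in\{0,1,\dots\}^k$. On each cube choose a nondecreasing function within $\ep m/r$ of $f$, and add $(2|j|_1+1)\ep m/r$ to it. The result is nondecreasing on the whole grid and lies between $f$ and $f+(2k+2)\ep$. The operation preserves volume.

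On any cube there is a \emph{default} set of choices contributing $\log(\ep/k)$ per site. At the site with local coordinates $y\in\{0,\dots,m-1\}^k$, add to $f$ any number in $\frac{\ep}{kr}[\,|y|_1,|y|_1+1]$.

\begin{lemma}\label{lem:sigma}
We have $\liminf_rE_r(u,\ep)\ge s(u)$ for every $\ep>0$. The function $\sigma$ is continuous, superadditive and homogeneous of degree one on $[0,\infty)^k$, and
\[
\min_iu_i\le\sigma(u)\le e\min_iu_i.
\]
\end{lemma}
\begin{proof}
Gluing with $f=u\cdot x$ and $m$ fixed, using the default on truncated cubes, gives $\liminf_rE_r(u,(2k+2)\ep)\ge E_m(u,\ep)$. This proves the first claim. Homogeneity follows by scaling. Superadditivity follows from the first claim and the Brunn--Minkowski inequality, since $e^{\Ent_r}$ is $r$ times the $r^k$th root of the volume.

Adding to $u\cdot x$ arbitrary numbers in $[0,\min_iu_i/r]$ preserves monotonicity, which gives the lower bound. On each line in direction $i$, the values form an increasing $r$-tuple in an interval of length at most $u_i+2\ep$. Hence
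\begin{equation}\label{eq:seps}
s_\ep(u)\le\log\bigl(e(u_i+2\ep)\bigr),
\end{equation}
which gives the upper bound. Continuity follows from concavity in the interior and from these bounds at the boundary.
\end{proof}

A nondecreasing real function of several variables is differentiable almost everywhere~\cite{CC}. We write $\nabla f$ for this pointwise gradient. If $f$ is bounded on $B$, then $\partial_1f$ is integrable, so
\[
I(f)=\int_Bs(\nabla f)\in[-\infty,\infty)
\]
is well defined.

\begin{lemma}\label{lem:entropy}
Let $f:B\to[0,A]$ be nondecreasing.
\begin{enumerate}
\item[(a)] Let $f_r$ be nondecreasing grid functions converging to $f$ in $L^1(B)$ along some sequence of $r$, and let $\ep>0$. The nondecreasing grid functions $\phi$ with $f_r\le\phi\le f_r+\ep$ form a set with $\liminf\Ent_r\ge I(f)$.
\item[(b)] If $S>I(f)$, there is $\delta>0$ such that, for large $r$, the nondecreasing grid functions with values in $[0,A]$ and $\|\phi-f\|_1\le\delta$ form a set with $\Ent_r<S$.
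\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\ep>0$, and cut $B$ into cubes $Q$ of side $1/\ell$. Let $a_Q$ be the affine function agreeing with $f$ at the top vertex of $Q$ and at the $k$ adjacent vertices. Let $u_Q\ge0$ be its gradient. (On cubes touching $\partial B$ these need not be defined.) Call $Q$ \emph{good} if its concentric triple lies in $B$ and $|f-a_Q|\le\ep/(3\ell)$ there. For almost every $x$, differentiability shows that the cube containing $x$ is good for large $\ell$, and that $u_Q\to\nabla f(x)$.

Put $m=\lfloor r/\ell\rfloor$ and cut the grid into cubes with $m$ sites per side. For fixed $\ell$, the full grid cubes converge to the cubes $Q$, and only $O(r^{k-1})$ sites are left over. If $r$ is large and a nondecreasing grid function is close enough to $f$ in $L^1$, then for every good $Q$ it is within $\ep m/(2r)$ of $a_Q$ on the corresponding grid cube. This follows by comparing each site with nearby points above and below it at which the function is close to $f$.

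(a) Glue around $f_r$. On a good cube use either the functions within $\ep m/(2r)$ of $a_Q$ or the default, whichever contributes more. Elsewhere use the default. As $r\to\infty$, a good cube contributes at least $\max\{s(u_Q),\log(\ep/k)\}$ per site, by Lemma~\ref{lem:sigma}. All contributions are at least $\log(\ep/k)$, so Fatou's lemma as $\ell\to\infty$ gives the lower bound $I(f)$. The functions produced lie between $f_r$ and $f_r+(2k+2)\ep$, and $\ep$ was arbitrary.

(b) Take $L$ such that $\{|\nabla f|_1=L\}$ is null, and keep only the good cubes with $|u_Q|_1<L$. For small $\delta$, each kept cube contributes at most $s_\ep(u_Q)+o(1)$ per site. Suppose that the remaining sites form a proportion $p$ of the grid. If $n_j$ of them lie on the $j$th line in direction $1$, their values range over a set of volume at most
\[
\prod_jA^{n_j}/n_j!\le\bigl(eA/(pr)\bigr)^{pr^k},
\]
by convexity of $n\log n$. Their total contribution is thus at most $p\log(eA/p)$.

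Let $\ell\to\infty$. We have $s_\ep(u_Q)\le s_{2\ep}(\nabla f(x))$ once $|u_Q-\nabla f(x)|_1\le\ep$, and \eqref{eq:seps} bounds these terms above. The reverse Fatou lemma gives the upper bound
\[
\int_{\{|\nabla f|_1<L\}}s_{2\ep}(\nabla f)+p_L\log(eA/p_L),\qquad p_L=\vol\{|\nabla f|_1\ge L\}.
\]
This tends to $I(f)$ as $\ep\to0$ and then $L\to\infty$. Choose $L,\ep,\ell,\delta$ in that order.
\end{proof}

We can now define the limit shape, by a Wulff construction. For $x\in(0,\infty)^k$ put
\[
\psi(x)=\min\{u\cdot x:\sigma(u)\ge1\},\qquad W_k=c_k\psi^k,
\]
where $c_k$ is chosen so that $\vol\{W_k\le1\}=1$. The function $\psi$ is nondecreasing, concave and homogeneous of degree one, and Lemma~\ref{lem:sigma} gives $|x|_1/e\le\psi(x)\le|x|_1$. By definition,
\begin{equation}\label{eq:dual}\sigma(u)\psi(x)\le u\cdot x.
\end{equation}
Every minimizer in the definition of $\psi(x)$ is a supergradient of $\psi$ at $x$. So wherever $\psi$ is differentiable, $\sigma(\nabla\psi(x))=1$, and equality in \eqref{eq:dual} holds only when $u$ is a multiple of $\nabla\psi(x)$.

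\section{Proof of Theorem~\ref{thm:shape}}\label{sec:proof}
\begin{proof}
By \eqref{eq:omega}, it suffices to show that for each fixed $a$ with $\gamma:=\alpha(a)>0$, all but $o(t)$ cells of the piece of $\omega_\alpha(t)$ indexed by $a$ lie in $\lambda(t)$, in probability. If $k(a)=1$, then $W_1(x)=x$ and $\lambda(t)\cap\Pi_a$ is an initial segment of length $(\gamma+o(1))t$, so this is clear. Assume $k=k(a)\ge2$. Write $\Pi=\Pi_a$ and $W=W_k$, and identify $\Pi$ with $\N^k$.

\medskip
\textbf{Stage 1: Rescale the flat.}
For $r\ge1$ put
\[
h_r(x)=r^{-k}\,T(\lceil rx\rceil),\qquad x\in(0,\infty)^k.
\]
This is a random element of the space of nondecreasing functions $(0,\infty)^k\to[0,\infty]$, modulo null sets. With local convergence in measure this space is compact and metrizable, by Helly's theorem. We shall prove that $h_r\to W/\gamma$ in probability. Taking $r=t^{1/k}$ then gives the required containment.

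Let $\HH$ be the set of $h$ such that $\limsup_r\PP(h_r\in U)>0$ for every neighborhood $U$ of $h$. It is closed, and by compactness it suffices to show that $W/\gamma$ is its only element. The dilations
\[
D_\tau h(x)=e^{-\tau}h(e^{\tau/k}x)
\]
are jointly continuous in $\tau$ and $h$, and send $h_r$ to $h_{r'}$ with $r'=e^{\tau/k}r$. So they preserve $\HH$, and integer values of $r$ suffice in its definition. If events $E_r$ have probability tending to one, then each $h\in\HH$ is a limit of functions $h_r$ evaluated at outcomes in $E_r$.

\medskip
\textbf{Stage 2: Bound the limit profiles.}
Put $\pi(x)=\prod_ix_i$. We claim that every $h\in\HH$ satisfies
\begin{equation}\label{eq:apriori}
\pi\le h\le C_\gamma W,\qquad \vol\{h<t\}=\gamma t\quad(t>0).
\end{equation}
A cell $y\in\N^k$ lies above at least $\pi(y)$ cells, counting itself, so $T(y)\ge\Gamma_{\pi(y)}$. Since $\Gamma_m/m\to1$, this gives $h\ge\pi$. It also gives, almost surely for large integers $r$,
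\begin{equation}\label{eq:floor}
h_r\ge\pi^2/2\quad\text{at every grid point of }B.
\end{equation}

Fix $t,\kappa>0$, and count the cells $y\in\lambda(tr^k)\cap\Pi$ with $\min_iy_i>\kappa r$. For fixed $L$, the number with $\min_iy_i>L$ is $(\gamma_L+o(1))tr^k$, where $\gamma_L=\alpha(U_L(a))\downarrow\gamma$. Apply \eqref{eq:freq} to the slabs $\{y_i\le\lfloor\kappa r\rfloor\}$ and $\{y_i\le L\}$. With probability tending to one, the number of cells with $L<y_i\le\kappa r$ is at most
\[
\Bigl(\alpha\{x:L<x_i<\infty\}+C(\kappa/t^{1/k})^\eta+o(1)\Bigr)tr^k.
\]
The first term tends to zero as $L\to\infty$. Our count, divided by $r^k$, therefore lies between $\gamma t-Ct(\kappa/t^{1/k})^\eta-o(1)$ and $\gamma t+o(1)$. The counted cells have $\pi(y/r)\le t+o(1)$, so after rescaling they lie in a bounded set. Passing to the limit,
\[
\vol\{h<t,\ \min_ix_i>\kappa\}\le\gamma t,\qquad
\vol\{h\le t,\ \min_ix_i>\kappa\}\ge\gamma t-Ct(\kappa/t^{1/k})^\eta.
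\]
Letting $\kappa\to0$ and varying $t$ gives $\vol\{h<t\}=\gamma t$. With $\kappa=ct^{1/k}$ for a small $c=c(\gamma)$, the second set has positive volume, so $h\le t$ on $(0,ct^{1/k}]^k$. This gives $h\le C_\gamma W$.

\medskip
\textbf{Stage 3: Limit profiles maximize entropy.}
We show that if $h\in\HH$, and $f$ is nondecreasing on a cube $B'=(0,R]^k$ with $0\le f\le h$, then
\begin{equation}\label{eq:max}
\int_{B'}s(\nabla f)\le\int_{B'}s(\nabla h).
\end{equation}
By dilation we may take $B'=B$. Suppose that $I(h)<S<S+2\theta<I(f)$ for some real $S$ and $\theta>0$. Choose $\ep>0$ so small that the nondecreasing function $g=(1+2\ep/\pi^2)^{-1}$ has $\int_B\log(1/g)<\theta$. Fix $A>\sup_{(0,2]^k}h$.

For $\delta>0$, let $\mathcal U_r$ be the set of nondecreasing grid functions $\phi$ with $\pi^2/2\le\phi\le A$ on the grid and $\|\phi-h\|_1\le\delta$. Since $h\in\HH$ and \eqref{eq:floor} holds,
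\begin{equation}\label{eq:likely}
\limsup_r\PP(h_r|_B\in\mathcal U_r)>0.
\end{equation}
If $\delta$ is small and $r$ is large, Lemma~\ref{lem:entropy}(b) gives $\Ent_r(\mathcal U_r)<S$. Moreover, for every $\phi\in\mathcal U_r$, the nondecreasing grid functions $\phi'$ with $0\le\phi'\le\min(f,\phi)+\ep$ form a set of entropy greater than $S+2\theta$. Otherwise a sequence of counterexamples with $\delta\to0$ and $r\to\infty$ would contradict Lemma~\ref{lem:entropy}(a), since $\min(f,h)=f$.

Each such $\phi'$ satisfies $g\phi'\le g(\phi+\ep)\le\phi$. Multiplication by $g$ lowers the entropy by less than $\theta$. So the set $\mathcal D(\phi)$ of nondecreasing grid functions between $0$ and $\phi$ has entropy greater than $S+\theta$.

Let $\mu\subset\N^k$ be any diagram containing $[r]^k$, and identify $[r]^k$ with the grid. Given $F^\mu$ outside $[r]^k$, the restriction of $AF^\mu$ to $[r]^k$ is uniform on a set that contains $\mathcal D(\phi)$ whenever it contains $\phi$. It therefore lies in $\mathcal U_r$ with probability at most $e^{-\theta r^k}$.

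If $h_r|_B\in\mathcal U_r$, then $[r]^k\subseteq\lambda(Ar^k)$. Apply \eqref{eq:gibbs} at time $Ar^k$, and Corollary~\ref{cor:flat} with $n=3Ar^k$. The loss is a factor $e^{o(r^k)}$, so $\PP(h_r|_B\in\mathcal U_r)\to0$. This contradicts \eqref{eq:likely} and proves \eqref{eq:max}.

Taking $f=\pi$ in \eqref{eq:max} shows that $s(\nabla h)$ is integrable on every such cube.

\medskip
\textbf{Stage 4: A monotone quantity.}
Fix $h\in\HH$, and define almost everywhere
\[
b=\frac{x\cdot\nabla h}{kh},\qquad \rho=\frac{\sigma(\nabla h)\,\psi}{kh},\qquad z=\log\frac hW.
\]
By Stage 3 and \eqref{eq:dual}, $0<\rho\le b$. Thus
\begin{equation}\label{eq:defect}
1/\rho+b-2\ge0,\quad\text{with equality only if }\rho=b=1.
\end{equation}
We bound a weighted integral of $1/\rho$ using \eqref{eq:max}, and the same integral of $b$ by integrating along rays.

Let $\xi,\chi\ge0$ be smooth compactly supported functions on $\mathbb R$, and put
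\[
m=\frac{\chi(\log W)\,\xi(z)}h,\qquad
\Xi(v,w)=\int_{\log w}^\infty\chi(y)\,\xi(\log v-y)\,dy,\qquad
G(z)=\int_{-\infty}^ze^{-y}\xi(y)\,dy.
\]
The function $\Xi$ vanishes unless $w$ is bounded and $\log v$ lies in a compact set. It is nonincreasing in $w$, and both $\Xi/v$ and $\partial_v\Xi$ are bounded. For small $\ep$, therefore, $f=h-\ep\,\Xi(h,W)$ is nondecreasing, lies between $0$ and $h$, and equals $h$ outside some cube $B'$.

The gradient $\nabla f$ is a nonnegative combination of $\nabla h$ and $\nabla W$. We have $\sigma(\nabla W)=kW/\psi$, and at $(h,W)$ we have $-\partial_w\Xi=mh/W$. Superadditivity of $\sigma$ gives
\[
\sigma(\nabla f)\ge\bigl(1-\ep\,\partial_v\Xi+\ep m/\rho\bigr)\,\sigma(\nabla h).
\]
By \eqref{eq:max}, $\int\log(1-\ep\,\partial_v\Xi+\ep m/\rho)\,dx\le0$. Divide by $\ep$ and apply Fatou's lemma to get $\int m/\rho\le\int\partial_v\Xi$. An integration by parts in the definition of $\Xi$ turns this into
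\begin{equation}\label{eq:first}
\int m\,(1/\rho-1)\,dx\le\int\frac1h\int_{\log W}^\infty\chi'(y)\,\xi(\log h-y)\,dy\,dx.
\end{equation}

Next parametrize each ray from the origin by $w=W(x)$. Then $dx=dw\,d\vartheta$ for a probability measure $\vartheta$ on rays. Along almost every ray, $dz/dw=(b-1)/w$ almost everywhere. Since $h$ is nondecreasing along the ray, $G(z)$ has locally bounded variation and its derivative has nonnegative singular part. The same holds for $\chi(\log w)G(z)$, which has compact support. Its pointwise derivative is
\[
\frac{\chi'(\log w)\,G(z)}w+m\,(b-1),
\]
so the integral of this expression is at most zero. Integrating over rays gives
\begin{equation}\label{eq:second}
\int m\,(b-1)\,dx\le-\int\frac{\chi'(\log W)\,G(z)}W\,dx.
\end{equation}

Fix a smooth compactly supported probability density $\zeta$ on $\mathbb R$, and define
\[
\Phi_\xi(h)=\int\left(\frac1h\int_{\log W}^\infty\zeta(y)\,\xi(\log h-y)\,dy-\frac{\zeta(\log W)\,G(\log(h/W))}W\right)dx.
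\]
The integrand is bounded, depends continuously on the value $h(x)$, and vanishes outside a fixed bounded set. So $\Phi_\xi$ is bounded and continuous on $\HH$. A change of variables shows that replacing $\zeta$ by $\zeta(\cdot-\tau)$ gives $\Phi_\xi(D_\tau h)$.

For $\tau_1<\tau_2$, take $\chi(y)=\int_{y-\tau_2}^{y-\tau_1}\zeta$. Adding \eqref{eq:first} and \eqref{eq:second} yields
\begin{equation}\label{eq:mono}
0\le\int m\,(1/\rho+b-2)\,dx\le\Phi_\xi(D_{\tau_1}h)-\Phi_\xi(D_{\tau_2}h).
\end{equation}
In particular, $\Phi_\xi(D_\tau h)$ is nonincreasing in $\tau$.

\medskip
\textbf{Stage 5: Identify the limit.}
Suppose first that $h\in\HH$ and that $\Phi_\xi(D_\tau h)$ is constant in $\tau$ for every $\xi$. We claim that $h=W/\gamma$. By \eqref{eq:defect} and \eqref{eq:mono}, $\rho=b=1$ almost everywhere.

Along almost every ray, $\log h$ is a nondecreasing function of $\log w$ with derivative $1$ almost everywhere, so $h/w$ is nondecreasing. If $V(t)$ is the $w$-length of $\{h<t\}$ on that ray, it follows that $V(t)/t$ is nonincreasing in $t$. But $\int V(t)/t\,d\vartheta=\gamma$ for every $t$, by \eqref{eq:apriori}. Hence $V(t)/t$ is constant on almost every ray, and so is $h/W$.

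Thus $h$ agrees almost everywhere with each of its dilates, and its lower semicontinuous representative is homogeneous of degree $k$. By monotonicity, $x'\le e^\delta x$ then implies $h(x')\le e^{k\delta}h(x)$. So $h$ is locally Lipschitz.

Since $\rho=b$, equality holds in \eqref{eq:dual} with $u=\nabla h(x)$ for almost every $x$. The concave function $\psi$ is differentiable almost everywhere, so $\nabla h$ is a multiple of $\nabla\psi$ almost everywhere. Together with $b=1$, this gives $\nabla\log h=\nabla\log W$. Hence $h/W$ is constant, and \eqref{eq:apriori} identifies the constant as $1/\gamma$.

Now let $h\in\HH$ be arbitrary. Let $h^+,h^-\in\HH$ be limit points of $D_\tau h$ as $\tau\to+\infty$ and $\tau\to-\infty$. For every $\xi$ and $\tau'$, continuity and monotonicity give
\[
\Phi_\xi(D_{\tau'}h^\pm)=\lim_{\tau\to\pm\infty}\Phi_\xi(D_\tau h),
\]
which does not depend on $\tau'$. By the claim, $h^+=h^-=W/\gamma$. The monotone function $\Phi_\xi(D_\tau h)$ therefore has equal limits at both ends, and so is constant. Applying the claim once more gives $h=W/\gamma$, which completes the proof.
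\end{proof}

\noindent\textit{Remark.} Neither smoothness nor strict concavity of $\sigma$ is used. Their role is played by the almost everywhere differentiability of $\psi$, which suffices because \eqref{eq:dual} is applied at almost every point $x$. The argument does not compute $W_k$, and we know no formula for it when $k\ge3$.

\section*{AI Usage}
The proofs and the text of this paper were produced by an AI model.

\end{document}
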